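\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{conjecture}{Conjecture}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}[section]

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\eps}{\varepsilon}

\title{Covering by smaller homothets and Soltan's conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{document}

\maketitle

\begin{abstract}
We prove Soltan's conjecture: if a $d$-dimensional convex body is covered by finitely many of its smaller positive homothets, then the sum of the homothety coefficients is at least $d$. For $\alpha\geq 1$, we show that the sum of the $\alpha$-powers of the coefficients is at least $d-2\alpha-2$, which removes the factor $\ln^2 d$ from the error term of the previous bound. For simplices, we obtain the value $d+1-\lceil\alpha\rceil$ conjectured by Glazyrin for all $\alpha\in[0,d]$. We also disprove the generalized Hadwiger conjecture for these sums.
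\end{abstract}

\section{Introduction}\label{sect:intro}

Let $B\subset\R^d$ be a convex body, that is, a compact convex set with interior points. By a covering of $B$ we always mean a finite covering by smaller positive homothets,
\begin{equation}\label{eq:cover}
B\subseteq\bigcup_{i=1}^N(\lambda_iB+x_i),\qquad \lambda_i\in(0,1),\quad x_i\in\R^d.
\end{equation}
Following Glazyrin \cite{gla19b}, for $\alpha\geq0$ we denote by $g_\alpha(B)$ the infimum of $\sum_i\lambda_i^\alpha$ over all coverings of $B$, and by $g_\alpha(d)$ the infimum of $g_\alpha(B)$ over all convex bodies in $\R^d$. Both numbers are non-increasing in $\alpha$. The following conjecture was posed by V.~Soltan in 1990 (see \cite[Section 3.2]{bra06}).

\begin{conjecture}[Soltan]\label{conj:soltan}
Every covering of a $d$-dimensional convex body satisfies $\sum_i\lambda_i\geq d$.
\end{conjecture}

Equality holds for a simplex covered by $d+1$ homothets with coefficient $\frac d{d+1}$. Soltan and V\'as\'arhelyi \cite{sol93} settled the cases $d=2$ and $N=d+1$, Nasz\'odi \cite{nas10} proved the bound $(1-o(1))d$, and Glazyrin \cite{gla19a} settled the case of Euclidean balls. Ambrus \cite{amb23} obtained the analogous inequality for a simplex covered by negative homothets. Glazyrin \cite{gla19a,gla19b} also proposed an extension to other powers.

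\begin{conjecture}[Glazyrin]\label{conj:general}
For $0\leq\alpha\leq d$, $g_\alpha(d)=d+1-\lceil\alpha\rceil$.
\end{conjecture}

To our knowledge, the best general estimates so far are those of \cite{gla19b}: for $d\geq 3$,
\begin{equation}\label{eq:old}
d-\lceil\alpha\rceil\ln^2d\ \leq\ g_\alpha(d)\ \leq\ d+1-\lceil\alpha\rceil.
\end{equation}
The upper bound holds in every dimension and comes from illumination. A direction illuminates a boundary point of $B$ if the ray from this point in this direction meets the interior of $B$. By \cite[Theorem 1]{gla19b}, if $k\geq1$ directions illuminate the boundary of $B$ outside a set of Hausdorff dimension less than $\alpha$, then $g_\alpha(B)\leq k$.

The largest possible value of $g_0(B)$ is the subject of the Hadwiger conjecture $g_0(B)\leq2^d$. Recently Gorodzha \cite{gor26} proved that $g_0(B)\leq 2^d\,d\ln d\,(1+o(1))$. The next generalization is \cite[Conjecture 6]{gla19b}.

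\begin{conjecture}[Glazyrin]\label{conj:hadw}
For every convex body $B\subset\R^d$ and every integer $\alpha\in[0,d]$, $g_\alpha(B)\leq2^{d-\alpha}$.
\end{conjecture}

In this paper we prove Conjecture \ref{conj:soltan} and disprove Conjecture \ref{conj:hadw}. We prove Conjecture \ref{conj:general} for $\alpha\leq1$, and we verify its formula for simplices for all $\alpha$. For arbitrary bodies and $1<\alpha\leq d-1$ we improve \eqref{eq:old} but do not reach the conjectured value, so this part of Conjecture \ref{conj:general} remains open.

The paper is organized as follows. In Section \ref{sect:soltan} we pass from $B$ to the cone over $B$ and show by a topological argument that $g_1(d)=d$. In Section \ref{sect:low} we prove that $g_\alpha(d)\geq d-2\alpha-2$ for $\alpha\geq1$, and that $g_\alpha(d)\geq\frac{(d-\alpha)^2}{100d}$ for all $\alpha\leq d$. Section \ref{sect:simplex} is devoted to simplices. In Section \ref{sect:hadw} we show that $g_{d-2}(B)$ can be as large as $c\ln d$ with an absolute constant $c>0$, whereas Conjecture \ref{conj:hadw} predicts the bound $4$.

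\section{Cones and Soltan's conjecture}\label{sect:soltan}

In this section we prove our main result.

\begin{theorem}\label{thm:soltan}
For every covering \eqref{eq:cover} of a convex body $B\subset\R^d$, $\sum_{i=1}^N\lambda_i\geq d$.
\end{theorem}

We first fix notation for this section and the next. We discard the homothets that miss $B$, write $[N]=\{1,\ldots,N\}$, and set
$$C=\{(tx,t):x\in B,\ t\geq0\}\subset\R^{d+1},\qquad \eps_i=1-\lambda_i,\qquad v_i=(x_i,\eps_i).$$
The last coordinate $\ell(y)$ of a point $y\in\R^{d+1}$ is its \textit{height}. Let $C_1=B\times\{1\}$. The point $(x,1)-v_i$ belongs to $C$ exactly when $x\in\lambda_iB+x_i$. Hence the non-empty compact convex sets
$$D_i=C_1\cap(C+v_i)$$
cover $C_1$, and the cones $E_i=\{ta:a\in D_i,\ t\geq0\}$ cover $C$.

\begin{lemma}\label{lem:cone}
If $y\in E_i$ and $0\leq\tau\leq\ell(y)$, then $y-\tau v_i\in C$. Moreover, $C$ is contained in the convex cone generated by $v_1,\ldots,v_N$.
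\end{lemma}

\begin{proof}
If $y=ta$ with $a\in D_i$, then $y-\tau v_i=\tau(a-v_i)+(t-\tau)a\in C$. In particular, from any point of $C$ of height at least $1$ we can subtract some $v_i$ and remain in $C$. Each such step lowers the height by at least $\min_i\eps_i$. Thus, for $y\in C$ and $t>0$, the point $ty$ is a non-negative combination of the $v_i$ plus a point of $C$ of height less than $1$. We divide by $t$, let $t\to\infty$, and use that a finitely generated cone is closed.
\end{proof}

For $y\in C$ we consider the simplicial complex
$$\Delta(y)=\Big\{I\subseteq[N]:\ y\in C+\sum_{i\in I}D_i\Big\}.$$
It is closed under taking subsets because $D_i\subset C$, and it contains the empty face. The covering condition implies that $\Delta(y)$ has a vertex when $\ell(y)\geq1$. The key lemma says that each further unit of height gives one more degree of acyclicity. It is modeled on the regularity bounds for Koszul cycles of Bruns, Conca and R\"omer \cite{bru11} and of Conca and Murai \cite{con15}; the averaging at the end of the proof corresponds to their splitting argument in characteristic zero.

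All homology and cohomology is taken with rational coefficients. We use the Vietoris--Begle theorem \cite[Theorem 6.9.15]{spa66}: if all fibers of a continuous surjection between compact Hausdorff spaces have zero reduced \v Cech cohomology in degrees at most $j$, then the map induces isomorphisms of \v Cech cohomology in degrees at most $j$.

\begin{lemma}\label{lem:link}
Let $r$ be a positive integer and let $y\in C$ satisfy $\ell(y)\geq r$. Then $\widetilde H_j(\Delta(y))=0$ for $-1\leq j\leq r-2$.
\end{lemma}

\begin{proof}
The set
$$Y=\{(a_1,\ldots,a_r)\in C_1^r:\ y-a_1-\ldots-a_r\in C\}$$
is compact and convex. It is non-empty, since we can take $a_l=y/\ell(y)$ for all $l$. For a set $\phi\subseteq[r]\times[N]$ of pairs with distinct first entries, let
$$Y_\phi=\{a\in Y:\ a_l\in D_i\text{ for all }(l,i)\in\phi\}.$$
Those $\phi$ for which $Y_\phi\neq\emptyset$ form a simplicial complex $X$. Consider the compact set
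$$Z=\bigcup_{\emptyset\neq\phi\in X}Y_\phi\times|\phi|\ \subseteq\ Y\times|X|$$
and its two projections. The fiber over a relative interior point of a simplex $|\phi|$ is the non-empty convex set $Y_\phi$. The fiber over $a\in Y$ is the join of the $r$ non-empty finite sets $\{i:a_l\in D_i\}$, $l\in[r]$, so its reduced cohomology vanishes in degrees at most $r-2$. By the Vietoris--Begle theorem, $X$, $Z$ and $Y$ have the same cohomology in these degrees. Since $Y$ is convex, $\widetilde H_j(X)=0$ for $j\leq r-2$.

The map $(l,i)\mapsto i$ is a simplicial map $X\to\Delta(y)$. Indeed, if $a\in Y_\phi$, we keep one summand $a_l$ for each index $i$ occurring in $\phi$ and absorb the other summands in $C$. Denote the induced map of oriented chains by $p$.

Conversely, let $I=\{i_1,\ldots,i_m\}\in\Delta(y)$ with $m\leq r$, and let $l_1,\ldots,l_m\in[r]$ be distinct. Write $y=c+b_1+\ldots+b_m$ with $c\in C$ and $b_s\in D_{i_s}$. Then $\ell(c)\geq r-m$. Taking $a_{l_s}=b_s$, and $a_l=c/\ell(c)$ for the remaining $r-m$ indices $l$, we see that $\{(l_1,i_1),\ldots,(l_m,i_m)\}\in X$. We can therefore define, for $0\leq m\leq r$,
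$$\rho[i_1,\ldots,i_m]=\frac{(r-m)!}{r!}\sum_{l_1,\ldots,l_m\text{ distinct}}[(l_1,i_1),\ldots,(l_m,i_m)].$$
An $(m-1)$-tuple of distinct indices can be completed in a given position in $r-m+1$ ways, so $\rho$ commutes with the augmented boundary operator. Also $p\rho$ is the identity. If $z$ is a reduced cycle in $\Delta(y)$ of degree at most $r-2$, then $\rho z=\partial w$ for a chain $w$ in $X$, and $z=p\rho z=\partial(pw)$.
\end{proof}

We will build a cubical complex that contains a non-trivial torus of dimension $N-d-1$ and whose descending links are the complexes $\Delta(y)$. As in the Morse theory of Bestvina and Brady \cite{bes97}, Lemma \ref{lem:link} allows us to push the homology class of this torus below the height $N-d$. On the other hand, every representative of the class must reach a height close to $\sum_i\eps_i$.

\begin{proof}[Proof of Theorem \ref{thm:soltan}]
Enlarging the homothets by an arbitrarily small amount, we may assume that all $\lambda_i$ and $x_i$ are rational. Define a linear map $\pi:\R^N\to\R^{d+1}$ by $\pi(e_i)=v_i$. It is surjective by Lemma \ref{lem:cone}, so its kernel $W$ has dimension $k=N-d-1\geq0$. By rationality, $\Lambda=W\cap\Z^N$ is a lattice of rank $k$, and $W/\Lambda$ is a $k$-dimensional torus. We need to show that $\sum_i\eps_i\leq k+1$.

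Fix $\delta\in(0,1)$. For $z\in(\Z-\delta)^N$ and $I\subseteq[N]$, consider the cube
$$[z,I]=\Big\{z-\sum_{i\in I}t_ie_i:\ 0\leq t_i\leq1\Big\}.$$
We call $\ell(\pi z)$ the height of this cube. Let $\mathcal K$ be the collection of cubes $[z,I]$ such that $\pi z\in C$ and $I\in\Delta(\pi z)$. The facets of $[z,I]$ are $[z,I\setminus\{i\}]$ and $[z-e_i,I\setminus\{i\}]$ for $i\in I$. If $[z,I]\in\mathcal K$, they belong to $\mathcal K$, because $D_i\subset C$ and $D_i-v_i\subset C$. Thus $\mathcal K$ is a cubical complex. All its vertices are mapped into $C$ by $\pi$, so $\pi(\mathcal K)\subseteq C$ by convexity.

The lattice $\Lambda$ acts freely on $\mathcal K$ by translations and preserves heights. Let $Q=\mathcal K/\Lambda$, and let $Q_{\leq t}$ and $Q_{<t}$ be the subcomplexes formed by the cells of height at most $t$ and less than $t$. The heights form a discrete subset of $[0,\infty)$, since the $\eps_i$ are rational.

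First we lower the homology classes of $Q$. The facets $[z-e_i,I\setminus\{i\}]$ have smaller height than $[z,I]$. Hence the cellular chain complex of the pair $(Q_{\leq t},Q_{<t})$ is a direct sum, over the vertices $z$ of $Q$ of height $t$, of the augmented chain complexes of $\Delta(\pi z)$ shifted by one degree. By Lemma \ref{lem:link} with $r=k+1$,
$$H_k(Q_{\leq t},Q_{<t})=\bigoplus_z\widetilde H_{k-1}(\Delta(\pi z))=0\qquad\text{for }t\geq k+1.$$
Every class in $H_k(Q)$ comes from some $Q_{\leq t}$. Applying the exact sequence of a pair finitely many times, we conclude that
\begin{equation}\label{eq:onto}
H_k(Q_{<k+1})\to H_k(Q)\quad\text{is surjective.}
\end{equation}

Next we find a non-trivial class. Triangulate the pointed cone generated by $v_1,\ldots,v_N$ into simplicial cones spanned by some of these vectors. By Lemma \ref{lem:cone}, the coordinates with respect to this triangulation give a continuous map $\sigma:C\to[0,\infty)^N$ with $\pi\sigma(y)=y$. Define a continuous map
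$$\Theta:Q\to W/\Lambda,\qquad\Theta(x)=x-\sigma(\pi x)\pmod\Lambda.$$
Choose points $a_i\in D_i$, and take $y_0$ so deep inside $C$ that
$$y_0+\pi([0,1]^N)\subset C+a_1+\ldots+a_N.$$
Then every cube $[z,[N]]$ meeting the affine subspace $\pi^{-1}(y_0)$ belongs to $\mathcal K$. Hence $Q$ contains the torus $\pi^{-1}(y_0)/\Lambda$, and $\Theta$ maps this torus homeomorphically onto $W/\Lambda$. In particular, $\Theta$ induces a non-zero map on $H_k$.

By \eqref{eq:onto}, the restriction of $\Theta$ to $Q_{<k+1}$ also induces a non-zero map on $H_k$. A $k$-dimensional torus with a point removed has $H_k=0$ (for $k=0$ it is empty), so this restriction takes the value $0$. After a translation by an element of $\Lambda$, we get a cube $[z,I]\in\mathcal K$ of height less than $k+1$ containing a point $x$ with $x=\sigma(\pi x)$. All coordinates of $x$ are non-negative, and $z_i\geq x_i$ for every $i$. Since $z_i\in\Z-\delta$, it follows that $z_i\geq1-\delta$ for every $i$. Therefore
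$$(1-\delta)\sum_{i=1}^N\eps_i\leq\ell(\pi z)<k+1=N-d.$$
Letting $\delta\to0$, we obtain $\sum_i\lambda_i=N-\sum_i\eps_i\geq d$.
\end{proof}

Together with monotonicity in $\alpha$ and the upper bound in \eqref{eq:old}, the theorem gives the following.

\begin{corollary}\label{cor:soltan}
For all $d$ and $0<\alpha\leq1$, $g_\alpha(d)=d$.
\end{corollary}

The case $\alpha=0$ of Conjecture \ref{conj:general} is classical. It also follows from Theorem \ref{thm:soltan}, which forces $N>d$.

\section{Lower bounds for higher powers}\label{sect:low}

In this section we prove two lower bounds on $g_\alpha(d)$ for general $\alpha$.

\begin{theorem}\label{thm:linear}
For all $d$ and all real $\alpha\geq1$, $g_\alpha(d)\geq d-2\alpha-2$.
\end{theorem}

Hence $\alpha\leq d+1-g_\alpha(d)\leq2\alpha+3$ for $1\leq\alpha\leq d$, while \eqref{eq:old} leaves a gap of a factor $\ln^2d$.

We will split the homothets into large ones, indexed by a set $L\subseteq[N]$, and small ones. Let
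$$A=C\setminus\bigcup_{i\in L}(C+v_i).$$
By Lemma \ref{lem:cone}, a point of $E_i$ of height at least $1$ lies in $C+v_i$. Thus
\begin{equation}\label{eq:A}
A\subseteq\{y\in C:\ell(y)<1\}\cup\bigcup_{j\notin L}E_j.
\end{equation}
The next lemma provides a measure on $A$ that behaves like a Frostman measure of dimension $s$. Its proof is a continuous version of counting standard monomials, in the spirit of Fr\"oberg's inequality for Hilbert series \cite{fro85}.

\begin{lemma}\label{lem:measure}
Let $\gamma>0$ and $s=d+1-\sum_{i\in L}\log_2(1+e^{-\gamma\eps_i})$. There is a probability measure $\mu$ on $A$ such that, for every $u\in\R^{d+1}$ and every integer $q\geq2$,
\begin{equation}\label{eq:frostman}
\int_{C+u}e^{-(q-1)\gamma\ell}\,d\mu\leq q^{-s}e^{-q\gamma\ell(u)}.
\end{equation}
\end{lemma}

\begin{proof}
For $\nu\in\Z_{\geq0}^L$ let $v_\nu=\sum_{i\in L}\nu_iv_i$, and let $M=\bigcup_\nu(C+v_\nu)$. Order the vectors $\nu$ lexicographically and define
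$$A_\nu=\{y\in C:\ y+v_\nu\notin C+v_{\nu'}\text{ for all }\nu'\succ\nu\}.$$
Each point of $M$ belongs to finitely many cones $C+v_\nu$, so the sets $A_\nu+v_\nu$ partition $M$. The order is invariant under translations, so $A_{\nu+e_i}\subseteq A_\nu$. In particular, $A_\nu\subseteq A_0\subseteq A$.

For $\beta>0$, let
$$P(\beta)=\prod_{i\in L}(1-e^{-\beta\eps_i}),\qquad\Phi(\beta)=P(\beta)\int_Me^{-\beta\ell}\,dy,\qquad w_\beta(y)=P(\beta)\sum_{\nu:\,y\in A_\nu}e^{-\beta\ell(v_\nu)}.$$
The number $\Phi(\beta)$ is positive, and it is finite because it is at most $\int_Ce^{-\beta\ell}\,dy$. The number $w_\beta(y)$ is the probability that $y\in A_\nu$, where the $\nu_i$ are independent geometric random variables with ratios $e^{-\beta\eps_i}$. These variables decrease stochastically as $\beta$ grows, so $w_\beta(y)$ is non-decreasing in $\beta$. The partition of $M$ gives $\int w_\beta e^{-\beta\ell}\,dy=\Phi(\beta)$. The sets $(A_\nu\cap(C+u))+v_\nu$ are disjoint subsets of $M+u$, and hence
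\begin{equation}\label{eq:shift}
\int_{C+u}w_\beta e^{-\beta\ell}\,dy\leq e^{-\beta\ell(u)}\Phi(\beta).
\end{equation}

Since $q$ is an integer, $qM\subseteq M$. A change of variables gives
$$q^{d+1}\int_Me^{-q\gamma\ell}\,dy\leq\int_Me^{-\gamma\ell}\,dy.$$
For $c>0$ the function $t\mapsto\ln(1-\exp(-ce^t))$ is concave, as its derivative is $\zeta/(e^\zeta-1)$ with $\zeta=ce^t$. Comparing its values at $0$, $\ln2$ and $\ln q$, we get
$$\frac{1-e^{-qc}}{1-e^{-c}}\leq q^{\log_2(1+e^{-c})}.$$
Applying this with $c=\gamma\eps_i$ for all $i\in L$, we obtain $\Phi(q\gamma)\leq q^{-s}\Phi(\gamma)$.

Let $\mu$ have the density $w_\gamma e^{-\gamma\ell}/\Phi(\gamma)$. Then \eqref{eq:frostman} follows from $w_\gamma\leq w_{q\gamma}$ and from \eqref{eq:shift} with $\beta=q\gamma$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:linear}]
We take $\gamma=(\alpha+1)\ln4$, $\lambda_*=\frac12-\frac1{8\alpha}$ and $L=\{i:\lambda_i\geq\lambda_*\}$. We first check that
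\begin{equation}\label{eq:large}
\log_2(1+e^{-\gamma\eps})\leq(1-\eps)^\alpha\qquad\text{for }0<\eps\leq1-\lambda_*.
\end{equation}
The function $t\mapsto\ln\log_2(1+e^t)$ is concave, since its derivative $\frac{x}{(1+x)\ln(1+x)}$ decreases in $x=e^t$. At $t=0$ it has value $0$ and slope $1/\ln4$. Hence, for $\eps\leq\frac1{\alpha+1}$,
$$\log_2(1+e^{-\gamma\eps})\leq e^{-(\alpha+1)\eps}\leq e^{-\alpha\eps/(1-\eps)}\leq(1-\eps)^\alpha.$$
For $\frac1{\alpha+1}\leq\eps\leq1-\lambda_*$, it suffices to show that $e^{-\gamma\eps}(1-\eps)^{-\alpha}\leq\ln2$. The left-hand side is log-convex in $\eps$. It is at most $e/4$ at the left endpoint and at most $\frac12(1-\frac1{4\alpha})^{-\alpha}\leq\frac23$ at the right endpoint. Both numbers are less than $\ln2$, so \eqref{eq:large} holds.

Assume that $\sum_i\lambda_i^\alpha\leq d-2\alpha-2$, and let $R=\sum_{j\notin L}\lambda_j^\alpha$. By \eqref{eq:large}, the number $s$ in Lemma \ref{lem:measure} satisfies $s\geq2\alpha+3+R$. From \eqref{eq:frostman} with $u=0$ and $q=2$,
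\begin{equation}\label{eq:bottom}
\mu(\{\ell<1\})\leq e^\gamma2^{-s}\leq2^{-R-1}.
\end{equation}

Now fix $j\notin L$ and an integer $q\geq2$ with $q\lambda_j<1$. Put $\kappa=(q-1)\gamma$. We integrate the identity
$$1=e^{-\kappa\ell(y)}+\int_0^{\ell(y)}\kappa e^{\kappa\tau}e^{-\kappa\ell(y)}\,d\tau$$
over $E_j$. By Lemma \ref{lem:cone}, $y\in C+\tau v_j$ for all $y$ and $\tau$ occurring here. Applying \eqref{eq:frostman} with $u=0$ and $u=\tau v_j$, we get
$$\mu(E_j)\leq q^{-s}\Big(1+\int_0^\infty\kappa e^{(\kappa-q\gamma\eps_j)\tau}\,d\tau\Big)=q^{-s}\Big(1+\frac{q-1}{1-q\lambda_j}\Big)\leq\frac{q^{1-s}}{1-q\lambda_j}.$$
Choose $q=\lceil\lambda_j^{-1/2}\rceil$, so that $q\geq 2$ and $q^2\lambda_j\geq1$. We claim that
$$q^2(1-q\lambda_j)(q^2\lambda_j)^\alpha\geq1,$$
and in particular $q\lambda_j<1$. If $q\geq3$, then $q\lambda_j\leq q/(q-1)^2\leq\frac34$, and the claim follows. The same bound $q\lambda_j\leq\frac34$ holds if $q=2$ and $\lambda_j\leq\frac38$. In the remaining case $q=2$ and $\frac38<\lambda_j<\lambda_*$, and the left-hand side is at least $(3/2)^\alpha/\alpha\geq1$.

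The claim and the inequality $s\geq2\alpha+3+R$ imply $\mu(E_j)\leq2^{-R}\lambda_j^\alpha$. Together with \eqref{eq:A} and \eqref{eq:bottom}, this gives $1\leq2^{-R}(\frac12+R)$, which is false for every $R\geq0$.
\end{proof}

Theorem \ref{thm:linear} gives no information for $\alpha\geq d/2$. The next bound shows that $g_\alpha(d)$ is of order $d$ whenever $\alpha/d$ stays bounded away from $1$. The projection step in its proof is borrowed from \cite{nas10,gla19b}.

\begin{theorem}\label{thm:range}
For all $d$ and $0\leq\alpha\leq d$, $g_\alpha(d)\geq\dfrac{(d-\alpha)^2}{100d}$.
\end{theorem}

\begin{proof}
Let $m=d-\alpha$ and $p=\sum_i\lambda_i^\alpha$. Comparing volumes gives $p\geq1$. We may assume that $p\leq m/10$, since otherwise the bound holds. In particular, $d\geq10$.

Let $k$ be the number of homothets with $\eps_i\leq1/d$. Each of them has $\lambda_i^\alpha\geq1/4$, so $k\leq4p$. Place the origin in the interior of $B$ and project along a $k$-dimensional subspace containing their translation vectors. These homothets are mapped into the interior of the image of $B$, so the other homothets cover its boundary. After one more projection along a line, the other homothets cover a convex body of dimension $d'=d-k-1\geq\alpha+m/2$. From now on, $C$, $A$, $v_i$ and $E_i$ refer to this covering, in which all $\eps_i>1/d$.

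Take $\gamma=\alpha+m/4$ and $L=\{i:\eps_i\leq\frac m{4d}\}$. Let $\mu_0$ be the probability measure on $C$ with density proportional to $e^{-\gamma\ell}$. For $i\in L$ we have $\gamma(1-\eps_i)\geq\alpha$ and $\gamma\eps_i\geq1/4$. Therefore $e^{-\gamma\eps_i}\leq\min\{\lambda_i^\alpha,e^{-1/4}\}$.

Starting from a point of $C$ and subtracting vectors $v_i$, $i\in L$, as long as we can remain in $C$, we arrive at a point of $A$. Thus $C\subseteq\bigcup_\nu(A+v_\nu)$. Since $1-x\geq e^{-2x}$ on $[0,e^{-1/4}]$, it follows that
$$\mu_0(A)\geq\prod_{i\in L}(1-e^{-\gamma\eps_i})\geq e^{-2p}.$$
On the other hand, the number $n=d'+1$ satisfies $\gamma+m/4\leq n\leq d$, so
$$\mu_0(\{\ell<1\})\leq e^{n-\gamma}\int e^{-(n-\gamma)\ell}\,d\mu_0=e^{n-\gamma}\Big(\frac\gamma n\Big)^n\leq e^{-(n-\gamma)^2/(2n)}\leq e^{-m^2/(32d)}.$$
For $j\notin L$, comparing volumes gives $\mu_0(E_j)\leq\lambda_j^{d'}\leq\lambda_j^\alpha e^{-m^2/(8d)}$. By \eqref{eq:A},
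$$e^{-2p}\leq(1+p)e^{-m^2/(32d)},$$
and hence $3p\geq m^2/(32d)$.
\end{proof}

\section{Covering numbers of simplices}\label{sect:simplex}

In this section we show that the formula of Conjecture \ref{conj:general} holds for simplices in the whole range of $\alpha$. The conjecture is thus equivalent to the statement that simplices minimize $g_\alpha$.

\begin{theorem}\label{thm:simplex}
If $T$ is a $d$-dimensional simplex and $0\leq\alpha\leq d$, then $g_\alpha(T)=d+1-\lceil\alpha\rceil$.
\end{theorem}

\begin{proof}
We use barycentric coordinates $t_0,\ldots,t_d$. The direction from the $l$-th vertex to the centroid illuminates all boundary points with $t_l>0$. So $d+1-\lceil\alpha\rceil$ such directions illuminate the boundary outside a face of dimension $\lceil\alpha\rceil-1$. The upper bound now follows from the illumination bound quoted in the introduction.

For the lower bound, we may assume by monotonicity that $\alpha$ is an integer. We use induction on $d$. The case $\alpha=0$ holds because a smaller homothet contains at most one vertex of $T$, and the case $\alpha=d$ follows by comparing volumes. Let $1\leq\alpha\leq d-1$.

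A homothet is given by inequalities $t_l\geq a_l$, and its coefficient is $1-\sum_la_l$. Replacing each $a_l$ by $\max\{a_l,0\}$ does not change its intersection with $T$ and does not increase the coefficient. Intersections that are empty or single points can be discarded. Hence we may assume that the homothets are $\{t:t_l\geq a_{il}\text{ for all }l\}$, where $a_{il}\geq0$ and $\sum_la_{il}=1-\lambda_i\in(0,1)$.

Let the first homothet be the largest one containing the vertex $t_0=1$. It has the form $\{t\in T:t_0\geq\eps\}$ with $\eps=1-\lambda_1$. The other homothets containing this vertex lie inside it, and we discard them.

For $0\leq\tau<\eps$, the section $\{t_0=\tau\}$ of $T$ is covered by the homothets with $i>1$. As these are closed, the same holds for $\tau=\eps$. The section is a $(d-1)$-dimensional simplex of size $1-\tau$. If $a_{i0}\leq\tau$, the $i$-th homothet cuts from it a homothetic simplex of size $(\lambda_i+a_{i0}-\tau)_+$, possibly degenerate or empty. This size is less than $1-\tau$, because $a_{il}>0$ for some $l\neq0$. If $a_{i0}>\tau$, the homothet misses the section. By the induction hypothesis, for $\beta\in\{\alpha-1,\alpha\}$ and $0\leq\tau\leq\eps$,
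$$\sum_{i>1,\ a_{i0}\leq\tau}(\lambda_i+a_{i0}-\tau)_+^\beta\geq(d-\beta)(1-\tau)^\beta,$$
where $0^0=0$.

We multiply the inequality for $\beta=\alpha-1$ by $\alpha$ and integrate it over $[0,\eps]$. We also take the inequality for $\beta=\alpha$ at $\tau=\eps$. This gives
\begin{align*}
\sum_{i>1,\ a_{i0}\leq\eps}\big(\lambda_i^\alpha-(\lambda_i+a_{i0}-\eps)_+^\alpha\big)&\geq(d+1-\alpha)(1-\lambda_1^\alpha),\\
\sum_{i>1,\ a_{i0}\leq\eps}(\lambda_i+a_{i0}-\eps)_+^\alpha&\geq(d-\alpha)\lambda_1^\alpha.
\end{align*}
Adding them, we get $\sum_{i>1}\lambda_i^\alpha\geq d+1-\alpha-\lambda_1^\alpha$, as required.
\end{proof}

\section{Generalized Hadwiger conjecture and products}\label{sect:hadw}

In this section we disprove Conjecture \ref{conj:hadw}. It is shown in \cite{gla19b} that cubes violate the illumination version of the conjecture but satisfy $g_\alpha([0,1]^d)=2^{d-\alpha}$, thanks to the tiling by cubes of half the size. We multiply the cube by a Euclidean ball $\mathbb B^q$ of high dimension, which makes homothets of intermediate size inefficient. The integration over one factor follows \cite[Proposition 1]{gla19b}, and the pigeonhole step is the standard one for $2$-independent families of sets (see \cite{kle73}).

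\begin{theorem}\label{thm:product}
Let $n\geq16$, $q\geq n^5$ and $d=n+q$. Then $g_{d-2}([0,1]^n\times\mathbb B^q)\geq\frac1{16}\log_2n$.
\end{theorem}

\begin{proof}
Consider a covering by homothets $Q_i\times B_i$, where $Q_i$ is a cube with side $\lambda_i$ and $B_i$ is a ball of radius $\lambda_i$. We call a homothet \textit{large} if $\lambda_i>1-\frac1n$, \textit{small} if $\lambda_i<\frac1{4n}$, and \textit{medium} otherwise.

Let $\mu$ be the uniform probability measure on the shell $1-\frac1q\leq\Vert x\Vert\leq1$ in $\R^q$. The shell contains more than half of the volume of $\mathbb B^q$, so $\mu(B_i)\leq2\lambda_i^q$ for all $i$.

For a medium homothet and $1-\frac1q\leq\rho\leq1$, the ball $B_i$ meets the sphere $\Vert x\Vert=\rho$ within a cap of angular radius $\theta<\pi/2$, where $\sin\theta=\lambda_i/\rho\leq1-\frac1{2n}$. If $\kappa_q$ denotes the volume of $\mathbb B^q$, then $\kappa_{q-1}/\kappa_q\leq\sqrt q$, and the normalized area of this cap is
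$$\frac{(q-1)\kappa_{q-1}}{q\kappa_q}\int_0^\theta\sin^{q-2}t\,dt\leq\frac{\sin^{q-1}\theta}{\sqrt q\cos\theta}\leq e\lambda_i^{q-1}\sqrt{\frac{2n}q}\leq\frac{16}n\lambda_i^q.$$
Set $\omega_i=n/16$ for medium homothets and $\omega_i=1/2$ for the others. Then $\omega_i\mu(B_i)\leq\lambda_i^q$ for all $i$, so
$$\sum_i\lambda_i^{d-2}\geq\int S(x)\,d\mu(x),\qquad\text{where }S(x)=\sum_{i:\,x\in B_i}\omega_i\lambda_i^{n-2}.$$
It remains to show that $S(x)\geq\frac1{16}\log_2n$ for each $x\in\mathbb B^q$. We fix $x$ and consider only the cubes $Q_i$ with $x\in B_i$. They cover $[0,1]^n$.

Each large cube contributes at least $1/8$ to $S(x)$, so we may assume that there are fewer than $\frac12\log_2n$ of them. To each coordinate $a\in[n]$ we assign the set of large cubes meeting the hyperplane $y_a=0$. There are at most $\sqrt n$ possible sets, so at least $\sqrt n$ coordinates receive the same set. If $a\neq b$ are two of these coordinates, no large cube meets the face $\{y_a=0,\ y_b=1\}$, since such a cube would meet both hyperplanes $y_b=0$ and $y_b=1$. This gives at least $n-\sqrt n\geq n/2$ faces of dimension $n-2$ that are covered by medium and small cubes only.

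Define the core of such a face as the set of its points whose other $n-2$ coordinates lie in $[\frac1{4n},1-\frac1{4n}]$. Each core has $(n-2)$-dimensional volume at least $1/2$, and a cube $Q_i$ covers at most $\lambda_i^{n-2}$ of this volume. Different cores are at $\ell_\infty$-distance at least $\frac1{4n}$, so a small cube meets at most one of them.

If the sum of $\lambda_i^{n-2}$ over the medium cubes is at least $1/4$, then $S(x)\geq n/64$. Otherwise the small cubes cover a volume of at least $1/4$ in each core, and $S(x)\geq n/16$. For $n\geq16$, both bounds are at least $\frac1{16}\log_2n$.
\end{proof}

Taking $n=\lfloor d^{1/6}\rfloor$ and using monotonicity in $\alpha$, we obtain the following.

\begin{corollary}\label{cor:hadw}
There is an absolute constant $c>0$ such that, for all sufficiently large $d$, some convex body $B\subset\R^d$ satisfies $g_\alpha(B)\geq c\ln d$ for all $\alpha\leq d-2$. In particular, for every fixed integer $m\geq2$, Conjecture \ref{conj:hadw} fails for $\alpha=d-m$ in all sufficiently large dimensions.
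\end{corollary}

The restriction $m\geq2$ is necessary, since $g_{d-1}(B)\leq2$ for every convex body \cite[Section 2]{gla19b}. The corollary does not affect the classical case $\alpha=0$.

\begin{thebibliography}{BMP05}

\bibitem[Amb23]{amb23}
G.~Ambrus, \emph{A generalization of Bang's lemma}, Proc. Amer. Math. Soc. \textbf{151} (2023); arXiv:2201.08823.

\bibitem[BB97]{bes97}
M.~Bestvina and N.~Brady, \emph{Morse theory and finiteness properties of groups}, Invent. Math. \textbf{129} (1997), 445--470.

\bibitem[BMP05]{bra06}
P.~Brass, W.~Moser, and J.~Pach, \emph{Research problems in discrete geometry}, Springer, New York, 2005.

\bibitem[BCR11]{bru11}
W.~Bruns, A.~Conca, and T.~R\"omer, \emph{Koszul cycles}, Combinatorial aspects of commutative algebra and algebraic geometry, Abel Symp., vol.~6, Springer, 2011, pp.~17--33.

\bibitem[CM15]{con15}
A.~Conca and S.~Murai, \emph{Regularity bounds for Koszul cycles}, Proc. Amer. Math. Soc. \textbf{143} (2015), 493--503.

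\bibitem[Fr\"o85]{fro85}
R.~Fr\"oberg, \emph{An inequality for Hilbert series of graded algebras}, Math. Scand. \textbf{56} (1985), 117--144.

\bibitem[Gla19a]{gla19a}
A.~Glazyrin, \emph{Covering a ball by smaller balls}, Discrete Comput. Geom. \textbf{62} (2019), 781--787.

\bibitem[Gla19b]{gla19b}
A.~Glazyrin, \emph{Covering by homothets and illuminating convex bodies}, arXiv:1905.10516.

\bibitem[Gor26]{gor26}
Y.~Gorodzha, \emph{Fractional illumination and the optimal exponential rate in Hadwiger's covering conjecture}, arXiv:2609.23913.

\bibitem[KS73]{kle73}
D.~J.~Kleitman and J.~Spencer, \emph{Families of $k$-independent sets}, Discrete Math. \textbf{6} (1973), 255--262.

\bibitem[Nas10]{nas10}
M.~Nasz\'odi, \emph{Covering a set with homothets of a convex body}, Positivity \textbf{14} (2010), 69--74.

\bibitem[SV93]{sol93}
V.~Soltan and \'E.~V\'as\'arhelyi, \emph{Covering a convex body by smaller homothetic copies}, Geom. Dedicata \textbf{45} (1993), 101--113.

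\bibitem[Spa66]{spa66}
E.~H.~Spanier, \emph{Algebraic topology}, McGraw-Hill, New York, 1966.

\end{thebibliography}

\end{document}
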